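# Isolated boundary singularities of $-\Delta u=u^q$ above the Sobolev exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bidaut-Véron, Ponce and Véron classified the isolated boundary singularities of positive solutions of $-\Delta u=u^q$ for $\frac{N+1}{N-1}<q<\frac{N+2}{N-2}$. For $\frac{N+2}{N-2}<q<\frac{N+1}{N-3}$ they had to assume $u\le C|x|^{-2/(q-1)}$. We prove that this bound always holds in that range, at boundary and interior singularities alike. For $q>\frac{N+1}{N-3}$, outside a finite set of exponents, we prove that every isolated boundary singularity is removable. In convex domains with zero boundary data, no exponent $q>\frac{N+1}{N-3}$ is excluded.

## 1. Introduction

Let $N\ge3$ and set
$$q_1=\tfrac{N+1}{N-1},\quad q_2=\tfrac{N+2}{N-2},\quad q_3=\tfrac{N+1}{N-3},\quad m=\tfrac2{q-1},\quad \alpha=N-2-2m,$$
with $q_3=\infty$ if $N=3$. Thus $q>q_2$ means $\alpha>0$, and $q>q_3$ means $\alpha>1$.

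Let $\Omega\subset\mathbb R^N$ be a smooth domain with $0\in\partial\Omega$ and inner normal $e_N$ at $0$. Given $0\le\zeta\in C^\infty(\partial\Omega)$, we study $u\in C^2(\Omega)\cap C(\overline\Omega\setminus\{0\})$ such that
$$-\Delta u=u^q,\quad u\ge0\ \text{ in }\Omega,\qquad u=\zeta\ \text{ on }\partial\Omega\setminus\{0\}.\tag{1}$$
A function $|x|^{-m}v(x/|x|)$ solves the equation exactly when
$$-\Delta_{S^{N-1}}v+m(N-2-m)v=v^q.\tag{2}$$
We call the singularity *removable* if $u$ extends continuously to $0$.

### Previous results

The main theorem of Bidaut-Véron, Ponce and Véron [2, Theorem 1.2] states that for $q_1<q<q_2$ the singularity is either removable or satisfies
$$|x|^mu(x)-\omega(x/|x|)\to0\qquad\text{as }x\to0.\tag{3}$$
Here $\omega$ is the positive solution of (2) on $S^{N-1}_+$ vanishing on the equator, extended by zero. They also treat $q=q_1$; the range $q<q_1$ is due to Bidaut-Véron and Vivier [4].

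Recently Ao, Katayama and Wei [1] and Song and Zou [12] constructed singular solutions across the subcritical range. At $q=q_2$, Xiong [14] obtained asymptotic results, and Wang and Xiong constructed log-periodic solutions, for which the dichotomy fails (see [1, §1]).

For $q>q_2$, the best classification I know of is conditional. By [2, Proposition 8.1 and Theorem 7.1], the dichotomy holds for $q_2<q<q_3$ **provided that**
$$u(x)\le C|x|^{-m}\quad\text{near }0.\tag{4}$$
The same hypothesis appears in the interior theory of Bidaut-Véron and Véron [3], and in the recent work of Xu and Yang [15, Theorem 1.3] on an equation with drift. The usual proof of (4) rests on a Liouville theorem in $\mathbb R^N$ that is false for $q\ge q_2$.

### New results

No growth, energy, symmetry or stability assumption is made. Constants may depend on $u$.

**Theorem 1.** *Let $q>q_2$ and let $u$ solve (1).*

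*(a) For small $r$, $\ \int_{\Omega\cap B_r}(|\nabla u|^2+u^{q+1})\le Cr^\alpha$.*

*(b) If $q_2<q<q_3$, then (4) holds, and either the singularity is removable or (3) holds.*

*(c) If $q>q_3$ and $\alpha$ is not an integer, the singularity is removable.*

*(d) If $\zeta(0)=0$ and $\Omega\cap B_R\subset\{x_N>0\}$ for some $R>0$, the singularity is removable for every $q>q_3$.*

**Theorem 2.** *Let $q>q_2$ and let $0\le u\in C^2(B_1\setminus\{0\})$ solve $-\Delta u=u^q$. Then the estimate in (a) holds on $B_r$. If $q<q_3$, then either the singularity is removable or*
$$|x|^mu(x)\to\big(m(N-2-m)\big)^{1/(q-1)}.$$

The threshold $q_3$ in (c) and (d) cannot be lowered, because $|x|^{-m}\omega(x/|x|)$ is a singular solution in the half-space for $q_1<q<q_3$. For $N=3$, Theorem 1 covers every supercritical exponent. I do not settle removability at $q=q_3$, nor for $\alpha\in\{2,\dots,N-3\}$ without the hypotheses of (d).

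### Method and tools

The main step is to prove that the energy is finite. The cutoff term in the Pohozaev identity has the same order as the energy. Proposition 6 shows that it has a favourable sign up to absorbable errors, even at a curved boundary.

The underlying inequality (8) is the infinitesimal form of the monotonicity of interaction energies under continuous Steiner symmetrization [5, 6]. The idea of using pairs of intervals to control a Pohozaev cutoff term comes from the proof of the Lane–Emden conjecture [10], which concerns subcritical entire solutions. Once the energy is finite, we adapt Pacard's monotonicity formula [11] and the defect measure method [8, 13, 7].

Besides standard linear elliptic theory, we use three results.

- **(K1)** [2, Theorem 1.1] For $q_1<q<q_3$, (2) has exactly one positive solution on $S^{N-1}_+$ vanishing on the boundary.
- **(K2)** [3, Theorem 6.1] For $q_2<q<q_3$, every positive solution of (2) on $S^{N-1}$ is constant.
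- **(K3)** (Marstrand; see [9, Theorem 14.10]) If $\nu\ne0$ is a Radon measure and $\lim_{t\to0}t^{-\alpha}\nu(B_t(y))$ exists in $(0,\infty)$ for $\nu$-a.e. $y$, then $\alpha$ is an integer.

## 2. Preliminaries

Throughout, $q>q_2$. We put $\kappa=\frac12-\frac1{q+1}=\frac1{2m+2}$, so that $\frac1{q+1}=m\kappa$ and $N\kappa-1=\alpha\kappa$.

The statements are local. Shrinking $\Omega$, we may assume that it is bounded, that $u\in C^{2,1/2}_{\rm loc}(\overline\Omega\setminus\{0\})$, and that $u>0$ in $\Omega$. Let $h\in C^2(\overline\Omega)$ be the harmonic extension of the boundary values, and set $w=u-h$.

We treat Theorem 2 at the same time. In this *interior case*, $\Omega=B_{1/2}$, $h=0$ and $w=u$.

Let $G$ be the Green function of $\Omega$ and $d=\operatorname{dist}(\cdot,\partial\Omega)$. Since $w$ is superharmonic and bounded below, and a point is polar,
$$0\le G[u^q]\le w\le u.\tag{5}$$

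*Fermi coordinates* at a boundary point are coordinates with $x_N=d$, in which the Euclidean metric $g$ satisfies $g(0)=I$ and $g_{iN}=\delta_{iN}$. In these coordinates
$$-\operatorname{div}(A\nabla w)=b\,u^q,\qquad b=\sqrt{\det g},\quad A=bg^{-1}.\tag{6}$$

Let $c_N|x|^{2-N}$ be the fundamental solution, and define
$$\mathcal G(t,p)=c_N\big(t^{2-N}-(t^2+4p)^{1-N/2}\big)=c_N'\int_0^p(t^2+4\tau)^{-N/2}d\tau .$$
Multiplying $t$ and $p$ by factors $1+O(\varepsilon)$ multiplies $\mathcal G$ by $1+O(\varepsilon)$. The Green function of $\mathbb R^N_+$ is $\mathcal G(|x-y|,x_Ny_N)$. That of a ball $B_R(z)$ is $\mathcal G(|x-y|,\delta(x)\delta(y))$, where $\delta(x)=(R^2-|x-z|^2)/(2R)$.

**Lemma 3.** *If $s$ is small and $d(x),d(y),|x-y|\le s$, then*
$$G(x,y)\ge(1-C\sqrt s)\,\mathcal G\big(|x-y|,d(x)d(y)\big).$$

*Proof.* Let $t=|x-y|$, assume $d(y)\le d(x)$, and let $\bar x,\bar y$ be the nearest boundary points.

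Suppose first that $d(x)\ge t^{3/2}$. Take an interior ball of fixed radius tangent at $\bar y$. Its function $\delta$ satisfies $|\delta-d|\le C|\cdot-\bar y|^2$ in $\Omega$. Since $|x-\bar y|^2\le C\sqrt s\,d(x)$ and $|y-\bar y|^2\le s\,d(y)$, we have $\delta\ge(1-C\sqrt s)d$ at both points. Monotonicity of Green functions in the domain gives the claim.

Now suppose that $d(x)<t^{3/2}$. Take $\hat x$ on the normal through $x$ with $d(\hat x)=2t^{3/2}$. The first case gives
$$G(\hat x,y)/d(\hat x)\ge(1-C\sqrt s)\,c_N'\,d(y)t^{-N}.$$
The standard bound $G(z,y)\le Cd(y)|z-y|^{1-N}$ and boundary Schauder estimates give
$$|D^2_zG(z,y)|\le Cd(y)t^{-N-1}\quad\text{in }\Omega\cap B_{t/4}(\bar x).\tag{7}$$
Hence $G(x,y)/d(x)$ and $G(\hat x,y)/d(\hat x)$ differ by at most $C\sqrt t\,d(y)t^{-N}$. Since $\mathcal G(t,p)\le c_N'pt^{-N}$, the claim follows. ∎

**Lemma 4.** *For small $r$, $\ \int_{\Omega\cap B_r}u^q\min(1,d/r)\le Cr^{N-2-m}$.*

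*Proof.* Call the integral $P$ and put $d_r=\min(1,d/r)$. On $\Omega\cap B_r$ we have $G(x,y)\ge cr^{2-N}d_r(x)d_r(y)$. This follows from Lemma 3, and is clear in the interior case. By (5), $u\ge cr^{2-N}d_rP$ there. Thus $P<\infty$ and $P\ge cr^{N-(N-2)q}P^q$. ∎

## 3. An inequality for directional energy

**Lemma 5.** *Let $H$ be $\mathbb R^N$ or $\mathbb R^N_+$, with Green function $G_H$. Let $0\le\rho\in C_c(\overline H)$ and $V=G_H[\rho]$. If $V\le\lambda\rho^{1/q}+M$ on $\{\rho>0\}$, where $\lambda,M\ge0$, then*
$$\int_H\Big(\tfrac12|\nabla V|^2+(\partial_1V)^2\Big)\le\int_H\Big(\tfrac{q\lambda}{q+1}\rho^{1+1/q}+M\rho\Big).$$

*Proof.* For a bounded interval $I=(i_-,i_+)$ with midpoint $c_I$, set
$$\beta_I(\phi)=\tfrac{|I|}2\big(\phi(i_-)+\phi(i_+)\big)=\int_I\big(\phi(s)+(s-c_I)\phi'(s)\big)ds .$$
Let $K\ge0$ be smooth, even and nonincreasing on $[0,\infty)$. Then
$$\int_I\!\int_J\big[2K(s-t)+(s-t)K'(s-t)\big]\,dt\,ds\le\beta_I(K*1_J)+\beta_J(K*1_I).\tag{8}$$
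Indeed, the right side minus the left side equals $-c\,\Phi'(c)$, where $c=c_I-c_J$ and $\Phi=K*1_{I-c_I}*1_{J-c_J}$. This is nonnegative because $\Phi$ is even and nonincreasing on $[0,\infty)$.

On each line parallel to $e_1$, write $\rho=\int_0^\infty\sum_I1_I\,d\tau$, where $I$ runs over the components of $\{\rho>\tau\}$. On two distinct such lines, $G_H(x,y)=K(x_1-y_1)$ with $K$ as above. Sum (8) over the intervals, and integrate over both levels and both lines.

The left side converges absolutely and equals
$$\iint\big[2G_H+(x_1-y_1)\partial_{x_1}G_H\big]\rho(x)\rho(y)\,dx\,dy=\int_H\big(|\nabla V|^2+2(\partial_1V)^2\big).$$
For $H=\mathbb R^N$, this identity holds because the kernel has Fourier symbol $|p|^{-2}+2p_1^2|p|^{-4}$. For the half-space it follows by odd reflection.

By Tonelli's theorem, the right side is twice the integral of $\sum_I\beta_I(V)$ over lines and levels. At the endpoints of $I$ we have $\rho=\tau$, so the right side is at most
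$$2\int_0^\infty(\lambda\tau^{1/q}+M)\,|\{\rho>\tau\}|\,d\tau .$$
This is the stated bound. ∎

Let $\ell(x)$ be the Euclidean length of the Fermi coordinates of $x$ based at $0$, defined in a full neighbourhood of $0$. In the interior case let $\ell=|x|$. The field $Y=\ell\nabla\ell$ is smooth, is tangent to $\partial\Omega$, and satisfies $DY=I+O(|x|)$. Put $\xi=Y/|Y|$.

In this section and the next, $k$ is a constant depending only on $N$ and $q$, which may increase from line to line.

**Proposition 6.** *Let $r,\varepsilon>0$ be small. Let $\varphi\ge0$ be Lipschitz and supported in $\{r\le\ell\le2r\}$. Put $\|\varphi\|=\sup(\varphi+r|\nabla\varphi|)$ and $S=\{x\in\Omega:\operatorname{dist}(x,\operatorname{supp}\varphi)<\varepsilon r\}$. Then*
$$\int_\Omega\varphi\Big(\tfrac12|\nabla w|^2+(\xi\cdot\nabla w)^2-\tfrac q{q+1}u^{q+1}\Big)\le C\|\varphi\|\Big(\varepsilon\int_Su^{q+1}+\varepsilon^{-k}r^\alpha\Big),$$
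*with $C$ independent of $r$, $\varepsilon$ and $\varphi$.*

*Proof.* Replace $u,w,\Omega$ by $r^mu(r\cdot)$, $r^mw(r\cdot)$, $\Omega/r$, which reduces us to $r=1$. The curvature bounds, Lemma 3 and the Lipschitz bound for $\xi$ on $\{\frac12<|x|<3\}$ are uniform under this dilation. Lemma 4 becomes
$$\int_{\Omega\cap B_3}u^q\min(1,d)\le C.\tag{9}$$
Let $s=\varepsilon^2$, $B=\Omega\cap B_s(z)$ and $B'=\Omega\cap B_{(1+\varepsilon)s}(z)$, where $z\in\mathbb R^N$ is such that $B$ meets $\operatorname{supp}\varphi$. We first prove
$$\int_B\Big(\tfrac12|\nabla w|^2+(\xi\cdot\nabla w)^2\Big)\le\Big(\tfrac q{q+1}+C\varepsilon\Big)\int_{B'}u^{q+1}+C\varepsilon^{-k}.\tag{10}$$

*Step 1: coordinates.* If $B_{5s}(z)\subset\Omega$, take $H=\mathbb R^N$ and rotate so that $\xi(z)=e_1$. Otherwise take $H=\mathbb R^N_+$ and Fermi coordinates at a boundary point $p$ with $|p-z|\le5s$. Since $\xi$ is tangential, we can arrange $\xi(p)=e_1$.

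In both cases (6) holds on $B'$ with $|A-I|+|b-1|+|\xi-e_1|\le Cs$ and $|DA|\le C$. Distances change by factors $1+O(s)$. So it suffices to prove (10) in these coordinates, with $e_1$ in place of $\xi$.

For $x\in B'$ we have
$$\int_{B'}G_H(x,y)\,b\,u^q\,dy\le(1+C\varepsilon)u(x)+C\varepsilon^{-k}.\tag{11}$$
If $H=\mathbb R^N_+$, this follows from (5) and Lemma 3. If $H=\mathbb R^N$, comparison with $B_{3s}(x)$ gives $G_H\le G+Cs^{2-N}$, and we use (5), (9) and $d\ge s$ on $B'$. In both cases we also have
$$|x-y|^{N-1}G_H(x,y)\le C\min(1,d(y))\qquad(x,y\in B').\tag{12}$$

*Step 2: a localized potential.* Choose a smooth $0\le\chi\le1$ that equals $1$ on $B_s(z)$, is supported in $B_{(1+\varepsilon)s}(z)$, and satisfies $|D^j\chi|\le C\varepsilon^{-3j}$ for $j=1,2$. Set
$$\phi=\chi^{N-1},\qquad\rho=\phi\,b\,u^q,\qquad V=G_H[\rho].$$
From $\chi(y)\le\chi(x)+C\varepsilon^{-3}|x-y|$ we get
$$\phi(y)\le(1+C\varepsilon)\phi(x)+C\varepsilon^{-k}|x-y|^{N-1}.$$
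Together with (9), (11) and (12), this gives on $B'$
$$V\le(1+C\varepsilon)\phi u+C\varepsilon^{-k}\le(1+C\varepsilon)\rho^{1/q}+C\varepsilon^{-k}.$$
Lemma 5 and Young's inequality now yield
$$\int_H\Big(\tfrac12|\nabla V|^2+(\partial_1V)^2\Big)\le\Big(\tfrac q{q+1}+C\varepsilon\Big)\int_{B'}u^{q+1}+C\varepsilon^{-k}.\tag{13}$$

*Step 3: comparison of gradients.* For $\psi\in\dot H^1_0(H)$, testing (6) with $\phi\psi$ gives
$$\int\nabla V\cdot\nabla\psi=\int\phi A\nabla w\cdot\nabla\psi-\int w\operatorname{div}(\psi A\nabla\phi).$$
Take $\psi=V-\phi w$ and use the Sobolev bound $\|\psi\|_{L^2(B')}\le C\|\nabla\psi\|_2$. We obtain
$$\|\nabla V-\phi\nabla w\|_2\le C\varepsilon\|\phi\nabla w\|_2+C\varepsilon^{-k}\|w\|_{L^2(B')}.$$
Since $\varepsilon^{-2k-1}w^2\le\varepsilon u^{q+1}+C\varepsilon^{-k'}$ for some $k'$, inequality (13) remains true with $\phi\nabla w$ in place of $\nabla V$. This proves (10).

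*Step 4: averaging.* Multiply (10) by $|B_s|^{-1}\sup_{B}\varphi$ and integrate in $z$. This supremum is at least $\varphi(x)$ for $x\in B$, and at most $\varphi(x)+3s\|\varphi\|$ for $x\in B'$. Moreover $B'\subset S$, and the ratio of the volumes of the two full balls is $(1+\varepsilon)^N$. Fubini's theorem gives the proposition. ∎

## 4. The energy is finite

**Proposition 7.** *The function $|\nabla w|^2+u^{q+1}$ is integrable near $0$.*

*Proof.* Let a function $\chi$ and a vector field $X$ be smooth and compactly supported in a small punctured ball about $0$, with $X$ tangent to $\partial\Omega$. Testing the equation with $\chi w$ and with $X\cdot\nabla w$ gives
$$\int_\Omega\chi(|\nabla w|^2-u^{q+1})=\tfrac12\int_\Omega w^2\Delta\chi-\int_\Omega\chi hu^q,\tag{14}$$
$$\int_\Omega\Big[\Big(\tfrac12|\nabla w|^2-\tfrac{u^{q+1}}{q+1}\Big)\operatorname{div}X-DX(\nabla w,\nabla w)\Big]=\int_\Omega u^qX\cdot\nabla h.\tag{15}$$

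Fix a small $r_0$ and a cutoff $\theta\in C_c^\infty(B_{r_0})$ equal to $1$ near $0$. For $r\ll r_0$ and $1\le t\le2$, set
$$M(t)=\int_{\Omega\cap\{\ell>tr\}}\theta u^{q+1}<\infty.$$
Given $1\le t<t'\le2$, let $\delta=(t'-t)/3$. Let $\eta$ be nondecreasing, equal to $0$ below $(t+\delta)r$ and to $1$ above $(t+2\delta)r$, with $|\eta^{(j)}|\le C(\delta r)^{-j}$ for $j\le3$. Put
$$\chi=\theta\,\eta(\ell),\qquad X=\chi Y,\qquad\varphi=\ell\,\eta'(\ell)|\nabla\ell|^2.$$
Terms containing derivatives of $\theta$ are bounded independently of $r$. Thus (15) gives
$$\int\chi\Big[\big(\tfrac{N-2}2-Cr_0\big)|\nabla w|^2-\big(\tfrac N{q+1}+Cr_0\big)u^{q+1}\Big]\le C+\int\varphi\Big[(\xi\cdot\nabla w)^2-\tfrac12|\nabla w|^2+\tfrac{u^{q+1}}{q+1}\Big].$$
Apply (14) with weight $\chi$ on the left and with weight $\varphi$ on the right. Since $\frac{N-2}2-\frac N{q+1}=\alpha\kappa>0$, for $r_0$ small we get
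$$cM(t')\le C+\int\varphi\Big[\tfrac12|\nabla w|^2+(\xi\cdot\nabla w)^2-\tfrac q{q+1}u^{q+1}\Big]+C\delta^{-3}\!\!\int_{\Omega\cap\{tr<\ell<2r\}}\!\!(r^{-2}u^2+u^q).$$
By Young's inequality, the last term is at most $\frac c4M(t)+C\delta^{-k}r^\alpha$. Since $\|\varphi\|\le C\delta^{-2}$, the middle term obeys the same bound, by Proposition 6 with $\varepsilon$ a small multiple of $\delta^2$. As $r^\alpha\le1$,
$$M(t')\le\tfrac12M(t)+C(t'-t)^{-k},$$
with $C$ independent of $r$.

Iterate along $t_i=1+\lambda^i$, where $\lambda<1$ and $\lambda^{-k}<2$. Since $M(1)<\infty$, we obtain $M(2)\le C$. Letting $r\to0$ shows that $u^{q+1}$ is integrable near $0$. Then (14), with $t=1$ and $t'=2$, bounds $\int\chi|\nabla w|^2$ uniformly in $r$. ∎

**Lemma 8.** *If $|x|^mu(x)\to0$ as $x\to0$, the singularity is removable.*

*Proof.* We have $u^{q-1}=o(|x|^{-2})$. For $0<\delta<m$, both $|x|^{-\delta}$ and $|x|^{-m}$ are therefore positive strict supersolutions of $-\Delta-u^{q-1}$ near $0$. Comparison gives $u\le C_\delta|x|^{-\delta}+\tau|x|^{-m}$ for every $\tau>0$. Hence $u^q\in L^p$ for all $p<\infty$. By Proposition 7, $w$ is an $H^1$ weak solution near $0$, so it belongs to $W^{2,p}$ there. ∎

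## 5. Monotonicity and blow-up

In Sections 5–7 we use Fermi coordinates at $0$. Extend $w$ oddly, and $g,A,b,h$ evenly, across $\{x_N=0\}$. The coefficients are Lipschitz. Near $0$ we have $w\in H^1\cap L^{q+1}$, $w$ is $C^{1,1}$ away from $0$, and
$$-\operatorname{div}(A\nabla w)=b\operatorname{sgn}(w)(|w|+h)^q.$$
In the interior case $g=I$ and no reflection is needed. Define
$$w_{z,r}(y)=r^mw\big(z+rg(z)^{-1/2}y\big),\qquad E(z,r)=\int_{B_1}\big(|\nabla w_{z,r}|^2+|w_{z,r}|^{q+1}\big),$$
$$L(W)=\tfrac12|\nabla W|^2-\tfrac1{q+1}|W|^{q+1},\qquad\Lambda W=y\cdot\nabla W+mW.$$
Call $(z,r)$ *admissible* if $|z|$ and $r$ are below a small fixed constant, and either $z=0$ or $r<|z|/2$.

In the equation for $W=w_{z,r}$, the rescaled $A$, $b$ and $h$ differ from $I$, $1$ and $0$ by $O(r^\gamma)$ in Lipschitz norm, where $\gamma=\min(1,m)$. Test with $X\cdot\nabla W$, using the primitive $b(|w|+h)^{q+1}/(q+1)$, and with $\chi W$. For admissible $(z,r)$ and fixed $C^2$ test functions supported in $\overline B_1$, we obtain
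$$\int\big[L(W)\operatorname{div}X-DX(\nabla W,\nabla W)\big]=O\big(r^\gamma(1+E(z,r))\big),\tag{16}$$
$$\int\chi(|\nabla W|^2-|W|^{q+1})-\tfrac12\int W^2\Delta\chi=O\big(r^\gamma(1+E(z,r))\big).\tag{17}$$
When $z=0$ we require $X(0)=0$. The errors caused by cutting off the origin then tend to zero, by Proposition 7 and Hardy's inequality.

Let $\psi=(1-|y|^2)_+^j$, with $j\ge3$ so large that $|\Delta\psi|\le C\psi^{2/(q+1)}$. Write $\nabla\psi=-\psi_1y$, so that $\psi_1>0$ in $B_1$. With $W=w_{z,r}$, set
$$\Theta(z,r)=\int\psi L(W)+\frac m2\int\psi_1W^2.$$
Clearly $|\Theta|\le C(E+E^{2/(q+1)})$.

**Lemma 9.** *If $(z,R)$ is admissible and $0<r\le R$, then $E(z,r)\le C(1+E(z,R))$, and*
$$\Theta(z,R)-\Theta(z,r)=\int_r^R\!\!\int\psi_1(\Lambda w_{z,s})^2\,dy\,\frac{ds}s+O\big(R^\gamma(1+E(z,R))\big).\tag{18}$$

*Proof.* Take $X=\chi y$ in (16) and use (17). Since $(m+1)|\nabla W|^2-m|W|^{q+1}=(2m+2)L(W)$, we get
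$$\int L(W)(\alpha\chi+y\cdot\nabla\chi)=\int\Lambda W\,\nabla W\cdot\nabla\chi+O\big(r^\gamma(1+E(z,r))\big).\tag{19}$$
For $\chi=\psi$ the left side is $-r\partial_r\int\psi L(W)$. Also $r\partial_rW=\Lambda W$. Hence
$$r\partial_r\Theta=\int\psi_1(\Lambda W)^2+O\big(r^\gamma(1+E(z,r))\big).\tag{20}$$

Next, $L(W)$ equals $\frac\kappa2(|\nabla W|^2+|W|^{q+1})$ plus a multiple of $|\nabla W|^2-|W|^{q+1}$. So (17), the choice of $j$ and Young's inequality give
$$\Theta(z,r)\ge cE(z,r/2)-C-Cr^\gamma E(z,r).$$
Combining this with (20),
$$E(z,r/2)\le C(1+E(z,R))+CR^\gamma\sup_{r\le s\le R}E(z,s).$$
Moreover $E(z,s)\le2^\alpha E(z,R)$ for $R/2\le s\le R$. Since $CR^\gamma\le\frac12$, we can take suprema and absorb the last term. This proves the first claim, and (18) follows by integrating (20). ∎

Taking $z=0$ proves **Theorem 1(a)** and the first assertion of Theorem 2.

**Lemma 10.** *There is $\varepsilon_0>0$ such that, if $(z,R)$ is admissible, $0<|z|<\varepsilon_0$ and $E(z,R)<\varepsilon_0$, then $|w(z)|\le R^{-m}$.*

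*Proof.* Otherwise there are $v_n=w_{z_n,R_n}$ with $0\ne z_n\to0$, $E(z_n,R_n)\to0$ and $|v_n(0)|>1$. The maximum of $(\frac12-|y|)^m|v_n(y)|$ on $\overline B_{1/2}$ tends to infinity. If it did not, a subsequence would be bounded in $C^1(B_{1/8})$, contradicting $\|v_n\|_{L^{q+1}(B_1)}\to0$.

Let $x_n$ be the point corresponding to this maximum, and let $s_n=|w(x_n)|^{-1/m}=o(R_n)$. For large $n$, $|w_{x_n,s_n}|\le2^m$ on $B_2$. A subsequence therefore converges in $C^1(\overline B_1)$ to some $W$ with $|W(0)|=1$.

On the other hand, $E(x_n,R_n/4)\le CE(z_n,R_n)\to0$. Also $\Theta(x_n,0^+)=0$, because $w$ is Lipschitz near $x_n$. By (18),
$$\int_0^{R_n/4}\!\!\int\psi_1(\Lambda w_{x_n,s})^2\,dy\,\frac{ds}s\to0.$$
Thus $\Lambda W=0$ in $B_{1/2}$. This forces $W(0)=0$, a contradiction. ∎

**Blow-up limits.** Let $r_n\to0$ and $w_n=w_{0,r_n}$. By Lemma 9, along a subsequence, $w_n\to W$ weakly in $H^1_{\rm loc}(\mathbb R^N)$ and strongly in $L^2_{\rm loc}$, and
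$$|\nabla w_n|^2dy\rightharpoonup\nu,\qquad(|\nabla w_n|^2+|w_n|^{q+1})\,dy\rightharpoonup\mu.$$
These measures do not charge the origin. By rescaling, (16), (17) and (19) hold for $w_n$, with errors $o(1)$, for test functions of any compact support. From (17), in the sense of distributions,
$$\mu=2\nu-\tfrac12\Delta(W^2),\qquad L(w_n)\to\kappa\big(\nu+\tfrac m2\Delta(W^2)\big).\tag{21}$$

For $z=0$ the double integral in (18) converges as $r\to0$. Hence
$$\Lambda w_n\to0\quad\text{in }L^2_{\rm loc}(\mathbb R^N),\tag{22}$$
and so $W=|y|^{-m}v(y/|y|)$ for some $v$. By (19) and (22), the limit of $L(w_n)$ annihilates every function $\alpha\chi+y\cdot\nabla\chi$. So does $\Delta(W^2)$, by homogeneity, and hence so do $\nu$ and $\mu$. This means that, for Borel sets $S$ and $\lambda>0$,
$$\nu(\lambda S)=\lambda^\alpha\nu(S),\qquad\mu(\lambda S)=\lambda^\alpha\mu(S).\tag{23}$$

We also have a regularity criterion.

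**(R)** *If $y_0\ne0$ and $t^{-\alpha}\mu(B_t(y_0))\to0$ as $t\to0$, then $w_n\to W$ in $C^1$ near $y_0$.*

Indeed, for a small fixed $t$ and all large $n$, we have $E(r_ny,r_nt)<\varepsilon_0$ for all $y\in B_t(y_0)$. Lemma 10 gives $|w_n|\le t^{-m}$ there, and elliptic estimates apply.

## 6. Proof of Theorem 1(b) and Theorem 2

Here $0<\alpha<1$. By (23), $\mu(B_R)=cR^\alpha$. For $y_0\ne0$ and small $t$, therefore,
$$\mu(B_t(y_0))\le c\big((|y_0|+t)^\alpha-(|y_0|-t)^\alpha\big)=O(t)=o(t^\alpha).$$
By (R), $w_n\to W$ in $C^1_{\rm loc}(\mathbb R^N\setminus\{0\})$. Since the sequence $r_n$ was arbitrary, (4) follows.

The profile $v$ is a nonnegative classical solution of (2), on $S^{N-1}_+$ with zero boundary values, or on $S^{N-1}$ in the interior case. By the strong maximum principle and (K1) or (K2), it is either zero or the unique positive solution.

The function $r\mapsto\max_{S^{N-1}}w_{0,r}$ is continuous, so only one of these two limits occurs as $r\to0$. If it is zero, Lemma 8 applies. Otherwise we obtain the stated asymptotics, because $h$ is bounded and Fermi coordinates differ from the original ones by $O(|x|^2)$. ∎

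## 7. Proof of Theorem 1(c)

**Lemma 11.** *In the boundary case with $\alpha>1$, every blow-up limit has $W=0$, and $\mu=2\nu$ is supported in $\{y_N=0\}$.*

*Proof.* Let $0\le\chi\in C_c^\infty(0,\infty)$ be nonzero. Put $X=\chi(|y|)e_N$ and $\Phi=\operatorname{div}X=\chi'(|y|)y_N/|y|$.

Repeat the derivation of (16) on $\mathbb R^N_+$. Up to $o(1)$, the boundary contribution to the right side is $\frac12\int_{\{y_N=0\}}b(r_ny)(\partial_Nw_n)^2\chi\ge0$. Hence
$$\int_{\mathbb R^N_+}\Big[L(w_n)\Phi-\frac{\chi'}{|y|}(y\cdot\nabla w_n)\,\partial_Nw_n\Big]\ge o(1).$$
Identity (17) also holds on $\mathbb R^N_+$, since $w_n$ vanishes on its boundary. The function $\Phi1_{\mathbb R^N_+}$ is continuous. Using (22), we can therefore pass to the limit:
$$0\le\kappa\int_{\mathbb R^N_+}\Phi\,d\nu+\frac m2\int_{\mathbb R^N_+}W^2\Big[\kappa\Delta\Phi-\partial_N\frac{\chi'}{|y|}\Big].\tag{24}$$

In polar coordinates $y=t\sigma$, (23) gives $d\nu=t^{\alpha-1}dt\,d\nu_0(\sigma)$. Set
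$$P=\int_{S^{N-1}_+}\sigma_Nv^2\,d\sigma,\qquad\beta=\int_0^\infty\chi't^{\alpha-1}dt=(1-\alpha)\int_0^\infty\chi t^{\alpha-2}dt<0.$$
We have $\Delta|y|^{-2m}=-2m\alpha|y|^{-2m-2}$ and $\Delta_{S^{N-1}}\sigma_N=-(N-1)\sigma_N$. Integration by parts in $t$ gives
$$\int_{\mathbb R^N_+}W^2\Delta\Phi=-(2m\alpha+N-1)\beta P,\qquad\int_{\mathbb R^N_+}W^2\partial_N\frac{\chi'}{|y|}=-(\alpha+1)\beta P.$$
Since $(2m+2)(\alpha+1)-2m\alpha-(N-1)=\alpha+1$, inequality (24) reads
$$0\le\kappa\beta\Big[\int_{S^{N-1}_+}\sigma_N\,d\nu_0+\frac{m(\alpha+1)}2P\Big].$$
Both terms in the bracket must vanish. The lemma follows by reflection and (21). ∎

Fix $y_0\ne0$ and $t<|y_0|$. Let $\chi_t=\chi(|y-y_0|/t)$, where $\chi$ is now smooth, nonincreasing, constant near $0$ and supported in $[0,1)$. The field $X=\chi_t\,(y-y_0)$ satisfies
$$DX(p,p)\le\chi_t|p|^2,\qquad\operatorname{div}X=N\chi_t-t\partial_t\chi_t.$$
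Since $W=0$, (16) and (21) give $\kappa\int\operatorname{div}X\,d\nu\le\int\chi_t\,d\nu$, that is,
$$\alpha\int\chi_t\,d\nu\le t\,\partial_t\!\int\chi_t\,d\nu.$$
Letting $\chi\uparrow1_{[0,1)}$, we see that $t^{-\alpha}\nu(B_t(y_0))$ is nondecreasing in $t$. It therefore has a finite limit as $t\to0$. If that limit is zero, (R) shows that $y_0\notin\operatorname{supp}\nu$.

Thus $\nu$ has positive finite $\alpha$-density $\nu$-almost everywhere. If $\alpha$ is not an integer, (K3) gives $\nu=0$. By (R), $w_n\to0$ uniformly on $S^{N-1}$. The sequence $r_n$ was arbitrary, so $|x|^mu\to0$, and Lemma 8 applies. ∎

## 8. Proof of Theorem 1(d)

We return to the original coordinates $x=(x',x_N)$ and show that $u$ is nondecreasing in $x_N$ near $0$.

By Lemma 11 and (R), $u\le C|x|^{-m}$ near $0$ in the cone $\{x_N\ge|x'|\}$. With Theorem 1(a) on $B_{4\varepsilon}$, this gives, for a small fixed $r_0$,
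$$\int_{\Omega\cap B_{r_0}\cap\{|x'|<2\varepsilon\}}(1+u^{q+1})\le C\varepsilon^\alpha+C\varepsilon^{N-1}\int_{2\varepsilon}^\infty t^{\alpha-N}dt\le C\varepsilon^\alpha.\tag{25}$$

*Step 1: decomposition.* Near $0$, $\Omega$ coincides with an epigraph $D=\{x_N>f(x')\}$, where $0\le f\in C_c^\infty(\mathbb R^{N-1})$. Shrinking $\Omega$, we may assume $\Omega\subset D$.

We have $w=G[u^q]$. Indeed, by (5) the difference is a nonnegative multiple of the Poisson kernel at $0$, and that kernel is not in $L^{q+1}$.

Since $h\ge0=h(0)$, we have $\partial_Nh(0)\ge0$. Fix a ball $B\Subset\Omega$. By Hopf's lemma, $h_1=h+G[u^q1_B]$ satisfies $\partial_Nh_1>0$ near $0$. As $u\ge h_1$, with equality on the boundary, $\partial_Nu>0$ on $\partial\Omega\setminus\{0\}$ near $0$.

Let $\chi$ be a cutoff equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$. Put $\rho=\chi(|x'|)\chi(x_N)u^q$ and
$$U=u-G_D[\rho]=h+G[u^q-\rho]-(G_D-G)[\rho].$$
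For $y$ near $0$, the functions $(G_D-G)(\cdot,y)$ are harmonic, uniformly bounded, and zero on $\partial\Omega$ near $0$. Hence $U$ is $C^1$ up to the boundary near $0$, and for small $R$
$$\partial_NU(0)\ge\partial_Nh_1(0)-C\|\rho\|_{L^1}>0.$$
Choose $R'<R$, and then $\delta<R/2$, so small that

- $\partial_NU\ge c>0$ in $Z=D\cap\{|x'|<R',\ x_N<2\delta\}$;
- $\partial_Nu>0$ in $D\cap\{R'\le|x'|\le2R,\ x_N\le2\delta\}$.

The second choice is possible because $f\ge0$, so that this set lies within $2\delta$ of a compact part of $\partial\Omega\setminus\{0\}$.

*Step 2: intervals.* Consider the components $I=(i_-,i_+)$ of $\{\rho>\tau\}$ on vertical lines in $D$ with $x'\neq0$. Write $\sum_I$ for summation over components followed by integration in $x'$ and $\tau$. Thus $\sum_I\int_I\phi=\int\rho\phi$.

Call $I$ *low* if $c_I<\delta$. In that case $i_+<2\delta$ and $\rho(x',i_+)=\tau\le\rho(x',i_-)$, so $\int_I\partial_Nu\le0$. In particular, every low interval lies in $Z$.

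For intervals on distinct lines, let $F(I,J)=\int_I\int_J\partial_{x_N}G_D(x,y)\,dy_N\,dx_N$. We need three facts.

**(i)** $F(I,J)+F(J,I)\ge0$. Indeed, $G_D(x+te_N,y+te_N)=G_{D-te_N}(x,y)\ge G_D(x,y)$ for $t\ge0$.

**(ii)** $F(I,J)\ge0$ if $c_I\le c_J$. To see this, let $*$ denote reflection in the plane $\{x_N=c_I\}$, and extend $G_D$ by zero. The set $D^-=D\cap\{x_N<c_I\}$ reflects into $D$. Put $K_x(y)=G_D(x^*,y)-G_D(x,y)$. For $y$ above the plane, the maximum principle in $x\in D^-$ gives
$$K_x(y)\ge0,\qquad K_x(y)+K_x(y^*)\ge0.$$
When $y^*\in D$, the poles in the second expression cancel. If $x$ is the lower endpoint of $I$, then $F(I,J)=\int_JK_x$. The part of $J$ below the plane reflects into $J$, so this integral is nonnegative.

**(iii)** $\partial_{x_N}G_D(x,y)\ge-CG_D(x,y)/|x-y|$ for $x,y\in Z$. Let $t=|x-y|$ and let $c_1$ be small. If $d(x)\le c_1t$, Lemma 3 and $G_D\ge G$ give $\partial_{x_N}G_D(\bar x,y)\ge c\,d(y)t^{-N}$. Estimate (7) holds also for $G_D$, so $\partial_{x_N}G_D(x,y)\ge0$. If $d(x)>c_1t$, use the gradient estimate for positive harmonic functions.

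*Step 3: low intervals form a null set.* Let $\eta(x')$ vanish for $|x'|\le\varepsilon$, equal $1$ for $|x'|\ge2\varepsilon$, and be linear in $|x'|$ in between. Write $\eta_I$ for its value on $I$. Then
$$0\ge\sum_{I\text{ low}}\eta_I\int_I\partial_Nu\ge c\sum_{I\text{ low}}\eta_I|I|+\sum_{I\text{ low}}\sum_J\eta_IF(I,J).$$
The double sum converges absolutely, since $|\nabla_xG_D|\le C|x-y|^{1-N}$ and $\rho$ is integrable and is bounded away from the origin.

By (ii), the terms with $J$ not low are nonnegative. Symmetrize the remaining terms. If $\eta_I\ge\eta_J$, then (i) and (iii) give
$$\eta_IF(I,J)+\eta_JF(J,I)\ge(\eta_I-\eta_J)F(I,J)\ge-\frac C\varepsilon\int_I\!\int_JG_D(x,y)\,1_{\{|y'|<2\varepsilon\}}.$$
Since $G_D[\rho]=u-U\le u+C$ in $Z$, estimate (25) yields
$$c\sum_{I\text{ low}}\eta_I|I|\le\frac C\varepsilon\int_{Z\cap\{|x'|<2\varepsilon\}}\rho\,G_D[\rho]\le C\varepsilon^{\alpha-1}.$$
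Letting $\varepsilon\to0$ gives $\sum_{I\text{ low}}|I|=0$.

Suppose that $u(x',s)>u(x',t)$ for some $|x'|<R'$ and $f(x')<s<t<\delta$. Then an open set of lines and levels would carry low intervals, which is impossible. Therefore $u(x)\le u(x',\delta)$ near $0$. So $u$ is bounded, and Lemma 8 completes the proof. ∎

## References

1. W. Ao, S. Katayama, J. Wei, *Boundary singularities for the Lane–Emden equation*, arXiv:2611.09221.
2. M.-F. Bidaut-Véron, A. C. Ponce, L. Véron, *Isolated boundary singularities of semilinear elliptic equations*, Calc. Var. PDE 40 (2011).
3. M.-F. Bidaut-Véron, L. Véron, *Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations*, Invent. Math. 106 (1991).
4. M.-F. Bidaut-Véron, L. Vivier, *An elliptic semilinear equation with source term involving boundary measures: the subcritical case*, Rev. Mat. Iberoam. 16 (2000).
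5. F. Brock, *Continuous Steiner-symmetrization*, Math. Nachr. 172 (1995).
6. J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, *Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics*, Invent. Math. 218 (2019).
7. H. Fu, W. Wang, Z. Zhang, *Quantitative stratification and sharp regularity estimates for supercritical semilinear elliptic equations*, arXiv:2408.06726.
8. F.-H. Lin, *Gradient estimates and blow-up analysis for stationary harmonic maps*, Ann. of Math. 149 (1999).
9. P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.
10. OpenAI, *The subcritical Hénon–Lane–Emden conjecture*, preprint, September 2026.
11. F. Pacard, *Partial regularity for weak solutions of a nonlinear elliptic equation*, Manuscripta Math. 79 (1993).
12. L. Song, W. Zou, *Boundary singularities for weak solutions of semilinear elliptic problems throughout the subcritical range*, arXiv:2611.19971.
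13. K. Wang, J. Wei, *Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems*, IMRN (2015).
14. J. Xiong, *The critical semilinear elliptic equation with isolated boundary singularities*, arXiv:1704.05651.
15. M. Xu, H. Yang, *On the structure of isolated singularities for semilinear elliptic equations*, arXiv:2608.08573.
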